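# Competing Exponentials and the Infinite-Volume Minimal Spanning Arborescence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimal spanning arborescence is the directed counterpart of the minimal spanning tree. Ray and Sen constructed its wired infinite-volume limit on a class of transient trees, using a self-interacting process called the loop contracting random walk. Their work left open whether the limit exists on graphs such as $\mathbb Z^d$. We answer this question for exponential weights by writing the contraction algorithm as a sequence of exponential races. The resulting likelihood is unchanged when all arcs are reversed. From this symmetry we deduce that the Green function of the loop contracting walk is dominated, as a quadratic form, by that of the ordinary random walk. We then show that on every transient graph the loop contracting walk is transient and the wired arborescence converges almost surely. On $\mathbb Z^d$, the limit exists for all $d\ge2$, each of its trees has one end for $d\ge3$, and there are infinitely many trees for $d\ge5$.

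## 1 Introduction

The minimal spanning arborescence is a classical object of combinatorial optimization. Each edge of a graph has a separate weight in each direction, and every vertex selects one outgoing arc so that all routes lead to a root at the least total cost. The optimum is found by the contraction algorithm of Chu and Liu (1965) and Edmonds (1967).

To illustrate, take two vertices $a,b$ and a root $r$. Give the arcs $a\to b$, $b\to a$, $a\to r$, $b\to r$ the weights $1,2,4,6$. The cheapest arcs out of $a$ and $b$ form a cycle. The algorithm contracts this cycle and compares the extra costs of leaving it, $4-1$ and $6-2$. It returns $b\to a\to r$, and so discards the cheapest arc of the graph. In a large graph such revisions cascade through nested cycles, and the arc at a fixed vertex need not settle as the boundary recedes.

For undirected random trees, the infinite-volume theory is well developed. Pemantle (1991) constructed the uniform spanning forest of $\mathbb Z^d$ and showed that it is disconnected exactly when $d\ge5$; Benjamini et al. (2001) extended the theory to general networks; Alexander (1995) and Lyons et al. (2006) studied the minimal spanning forest and its ends. A recent preprint (arXiv:2612.09960) shows that the minimal spanning forest is disconnected in high dimensions, addressing a question of Newman and Stein (1996). In both models, the limit exists because of a monotonicity in the domain.

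The directed model lacks this monotonicity. Its total weight has been studied on the complete graph (see Bagchi et al., 2026), and its infinite-volume theory begins with Ray and Sen (2024), the work closest to ours. For exponential weights, they described the algorithm by the *loop contracting random walk* and showed that transience of this walk gives an almost sure wired limit. They verified transience on a large class of transient trees. On nonamenable unimodular graphs, they proved one-endedness under the assumption of transience. To our knowledge, the existence of the limit has remained open on $\mathbb Z^d$ for every $d\ge2$.

Our starting point is an idea of Wu et al. (2025). To model persistence barcodes, they treat each merger in Kruskal's algorithm as a race among exponential variables. This gives a product likelihood, which depends only on the winning edges and on the time for which each edge was exposed. We write the corresponding likelihood for the contraction algorithm and observe that it is invariant under reversal of all arcs. The symmetry yields exact identities for the exposure times, although the position of the walk is not a Markov process.

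These identities give the following results for exponential weights.

- On every transient network, the loop contracting walk is transient and the wired arborescence converges almost surely. No symmetry or degree bound is needed (Theorem 2).
- On every transient Cayley graph, all trees of the limit have one end. There are infinitely many trees whenever the growth is faster than quartic (Theorem 3).
- The limit also exists on $\mathbb Z^2$, and hence on $\mathbb Z^d$ for all $d\ge2$ (Theorem 4).

Several ingredients have precedents. Struminsky et al. (2021) used product formulas for the execution traces of greedy algorithms, including the contraction algorithm. Our reversal symmetry was suggested by the time reversal of Dirichlet environments (Sabot, 2011; Sabot and Tournier, 2011), of which it is a zero-temperature analogue. Splitting a martingale into parts that are odd and even under reversal follows Lyons and Zheng (1988). The proof of one-endedness adapts the interlacement argument of Hutchcroft (2018), and the planar proof uses first-entrance arcs in the manner of Broder (1989) and Aldous (1990).

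Section 2 derives the likelihood and the comparison with the ordinary walk. Section 3 states the infinite-volume theory, and Section 4 treats the integer lattice. All proofs are in the Supplementary Materials.

## 2 Method

We first review the contraction algorithm, and then give its likelihood.

### 2.1 Background on arborescence and cycle contraction

A *network* is an infinite, connected, locally finite graph with vertex set $V$ and a positive rate on each edge. Parallel edges are allowed and loops are not. Each edge gives two opposite arcs $e,\bar e$ with the same rate $\lambda_e=\lambda_{\bar e}$. We write $e^-$ and $e^+$ for the tail and head of $e$. For a finite set $S$, let $\partial S$ be the set of arcs from $S$ to its complement, and put $\lambda(S)=\sum_{e\in\partial S}\lambda_e$. The weights $X_e$ are independent over all arcs, and $X_e$ is exponential with rate $\lambda_e$.

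An *arborescence* of a finite set $D\subset V$ consists of one outgoing arc at each vertex of $D$, with no directed cycle. Thus $V\setminus D$ acts as a wired root. Let $F_D$ be the almost surely unique arborescence of least weight. We write $F_D\to F$ if, for each $x$, the arcs of $F_D$ and $F$ at $x$ agree for all finite $D$ containing some finite set $D_0(x)$. This gives the same limit along every exhaustion of $V$. The components of such a limit are infinite trees.

**Blocks and exit arcs**

Start from the partition of $V$ into singletons. Each part $S$ receives a *height* and an *exit arc*,

$$
h_S=\min_{e\in\partial S}\Big(X_e-\sum_{B\subsetneq S:\ e^-\in B}h_B\Big),\qquad e_S=\text{the minimizing arc},\tag{1}
$$

where the sum runs over parts from earlier rounds. Almost surely there are no ties and all heights are positive. Each part $S$ points to the part containing $e_S^+$. In each round, every directed cycle of parts is merged into a new part, whose *children* are the parts on the cycle.

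A *block* is a set that is a part in some round. Blocks are finite, and any two are nested or disjoint. A *maximal block of $D$* is one that is maximal among the blocks contained in $D$.

For a block $S$ and $v\in S$, define a set of arcs $F(S,v)$ that leads every vertex of $S$ to $v$. It is empty if $S=\{v\}$. Otherwise, let $S_1,\dots,S_m$ be the children of $S$, with $v\in S_1$, and set

$$
F(S,v)=F(S_1,v)\cup\bigcup_{i=2}^m\Big(F(S_i,e_{S_i}^-)\cup\{e_{S_i}\}\Big).\tag{2}
$$

**Loop contracting walk**

A *chain from $x$* is a sequence $(S_1,\dots,S_m)$ of disjoint blocks with $x\in S_1$ and $e_{S_i}^+\in S_{i+1}$ for $i<m$. The loop contracting walk from $x$, or simply *the walk*, starts at the chain $(\{x\})$. In the state $(S_1,\dots,S_m)$, the block $S_m$ is *active* for a time $h_{S_m}$. The walk then follows $e_{S_m}$ to its head $v$.

- If $v$ has not been visited, the block $\{v\}$ is appended to the chain.
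- If $v\in S_i$, the blocks $S_i,\dots,S_m$ are replaced by their union.

The next lemma collects deterministic facts that are essentially known (Edmonds, 1967; Ray and Sen, 2024).

**Lemma 1.**

(a) *If the exit arcs of disjoint blocks $S_1,\dots,S_m$ form a directed cycle through these blocks, then $S_1,\dots,S_m$ are the children of a block.*

(b) *For finite $D$, the arborescence $F_D$ is the union of the sets $F(S,e_S^-)\cup\{e_S\}$ over the maximal blocks $S$ of $D$. Its weight is the sum of $h_B$ over all blocks $B\subset D$.*

(c) *When the walk starts in a block $S$, or enters it for the first time, it stays in $S$ until $S$ is active. Meanwhile it moves as the walk started at the entrance vertex. The states of the walk from $x$ are exactly the chains from $x$, and each occurs once.*

We use two consequences repeatedly. First, the walk can be run by examining only arcs whose tails it has visited. Second, suppose that the maximal blocks of $D$ cover $D$, as they do when $D$ is finite. Then, until it leaves $D$, the walk fills one maximal block, follows its exit arc, fills the next, and so on.

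### 2.2 Contraction likelihood

**Histories and competing exponentials**

We define a *hierarchy* on a finite set recursively. A singleton carries the trivial hierarchy. A hierarchy on a larger set is a partition into $m\ge2$ sets, each carrying a hierarchy, together with $m$ arcs that form a directed cycle through these sets.

A *shape* is a sequence of disjoint finite sets $S_1,\dots,S_m$, each carrying a hierarchy, together with an arc from $S_i$ to $S_{i+1}$ for each $i<m$. A *history* $\omega$ is a shape with a number $h_B>0$ attached to every set $B$ that occurs in it, at any level. On histories whose sets lie in $D$, define the measure

$$
W_D(d\omega)=\prod_{e\in\omega}\lambda_e\ \prod_{B\in\omega}\exp\{-\lambda(B)h_B\}\,dh_B.\tag{3}
$$

Let $\mathbb P_x$ be the law of the walk from $x$, and let $\tau$ be the time at which it leaves $D$. Its history $\omega_t$ records the current chain, all blocks that have been active, the arcs followed, and the time for which each block has been active so far. We write $\omega_\tau$ for the history just before the exit. In a history, $S_1$ and $S_m$ denote the first and last sets of the chain.

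**Lemma 2.** *The walk is a continuous-time Markov chain on its states, in which each arc $e$ leaving the active block is followed at rate $\lambda_e$. For finite $D$, $x\in D$, $e\in\partial D$ and measurable $\Phi\ge0$,*

$$
\mathbb E_x\int_0^\tau\Phi(\omega_t)\,dt=\int\Phi(\omega)\,\mathbf 1\{x\in S_1\}\,W_D(d\omega),\tag{4}
$$

$$
\mathbb E_x\big[\Phi(\omega_\tau);\ \text{exit by }e\big]=\lambda_e\int\Phi(\omega)\,\mathbf 1\{x\in S_1,\ e^-\in S_m\}\,W_D(d\omega).\tag{5}
$$

Formula (3) has the form of the competing exponentials likelihood of Wu et al. (2025), with $\partial B$ in place of their set of admissible edges.

**Excursions and reversal**

Let $\omega^*$ be obtained from $\omega$ by reversing every arc and the order of the chain, while keeping the sets and the numbers $h_B$. This is again a history. Since $\lambda_e=\lambda_{\bar e}$, the map $\omega\mapsto\omega^*$ preserves $W_D$.

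An *excursion* in $D$ enters by an arc $e$ from outside $D$, continues as the walk from $e^+$, and ends with the arc $e'$ by which that walk leaves $D$. Weighting the entrance arc by $\lambda_e$ defines a finite measure $\nu_D$ on excursions. By (5),

$$
\nu_D(e,d\omega,e')=\lambda_e\lambda_{e'}\,\mathbf 1\{e^+\in S_1,\ (e')^-\in S_m\}\,W_D(d\omega).
$$

Hence $\nu_D$ is invariant under $(e,\omega,e')\mapsto(\overline{e'},\omega^*,\bar e)$.

Say that a vertex is active when it belongs to the active block. For every $x\in D$ and $\Phi\ge0$,

$$
\nu_D\Big[\int_0^\tau\Phi(\omega_t)\,\mathbf 1\{x\text{ is active at time }t\}\,dt\Big]=\mathbb E_x\,\Phi(\omega_\tau^*).\tag{6}
$$

Indeed, by (4) the left side equals $\sum_{e\in\partial D}\lambda_e\int\Phi(\omega)\mathbf 1\{e^-\in S_1,\,x\in S_m\}W_D(d\omega)$. Substituting $\omega^*$ for $\omega$ and applying (5) gives the right side.

### 2.3 Comparison with the ordinary random walk

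The *exposure* $T_y$ is the total time for which $y$ is active before $\tau$. The Green function of the loop contracting walk is $g_D(x,y)=\mathbb E_xT_y$.

Let $G_D$ be the Green function of the ordinary random walk, which jumps along $e$ at rate $\lambda_e$ and is killed on leaving $D$. Put $\nabla f(e)=f(e^+)-f(e^-)$ and $\mathcal E(f)=\frac12\sum_e\lambda_e\nabla f(e)^2$, where the sum runs over arcs. For nonempty $A\subset D$, the capacity has the two standard descriptions

$$
\operatorname{Cap}_D(A)=\min\{\mathcal E(f):f=1\text{ on }A,\ f=0\text{ off }D\}=\max_\mu\ \langle\mu,G_D\mu\rangle^{-1},
$$

where $\mu$ ranges over probability vectors on $A$. Its counterpart for the loop contracting walk is the escape rate

$$
k_D(A)=\sum_{e\in\partial A}\lambda_e\,\mathbb P_{e^+}(\text{the walk leaves }D\text{ before visiting }A).
$$

The probability is taken to be one if $e^+\notin D$.

**Theorem 1** (Green function comparison). *For every network and every finite $D\subset V$, the following hold.*

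1. *For $x,y\in D$, we have $\nu_D[T_x]=1$ and $\nu_D[T_xT_y]=2g_D(x,y)$.*
2. *For every $\mu\in\mathbb R^D$, we have $0\le\langle\mu,g_D\mu\rangle\le\langle\mu,G_D\mu\rangle$.*
3. *For every nonempty $A\subset D$,*
$$
\tfrac12\operatorname{Cap}_D(A)\le k_D(A)=\nu_D(\text{the excursion visits }A)\le\lambda(A).
$$

*Remark 1.* The comparison does not hold entry by entry. Let $D=\{a,b\}$ with unit rates, where $a$ and $b$ are adjacent and each has one edge to the outside. Then

$$
g_D=\frac18\begin{pmatrix}5&3\\3&5\end{pmatrix},\qquad G_D=\frac13\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad G_D-g_D=\frac1{24}\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
$$

## 3 Asymptotic theory for the minimal spanning arborescence

We now let $D$ increase to $V$. We first treat the existence of the limit on a general network, and then its geometry on a Cayley graph.

### 3.1 Transience and existence of the limit

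Write $G=\lim_{D\uparrow V}G_D$. The network is *transient* if $G$ is fin. Let $H_x$ be the sum of the heights of all blocks containing $x$.

**Theorem 2** (Existence of the wired limit). *On every network, exactly one of the following alternatives holds.*

- **(T)** *Almost surely, every vertex belongs to finitely many blocks.*
- **(R)** *Almost surely, every finite set is contained in a block.*

*Under* (T), *there is a forest $F$ such that $F_D\to F$ almost surely. Every transient network satisfies* (T), *and on such a network $\mathbb EH_x\le G(x,x)$.*

*Remark 2.* A new block containing $x$ is formed each time the walk from $x$ returns to its contracted starting point. So (T) is the transience of the loop contracting walk. Finiteness of $H_x$ does not by itself give (T), because large blocks have small heights. The proof uses (6) to exclude infinitely many returns within a finite total height.

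### 3.2 Ends and number of trees

Consider the Cayley graph of an infinite group with a finite symmetric generating set, and give every edge rate one. We use two conditions.

- **(C1)** The group does not have polynomial growth of degree at most $2$.
- **(C2)** The group does not have polynomial growth of degree at most $4$.

Condition (C1) is equivalent to transience, so under (C1) the forest $F$ exists. Write $x\sim y$ if $x$ and $y$ belong to the same tree of $F$. An infinite tree has *one end* if any two of its infinite simple paths eventually coincide.

**Theorem 3** (Geometry of the limit).

1. *Under* (C1), *almost surely every tree of $F$ has one end.*
2. *Under* (C2), *we have $\mathbb P(x\sim y)\to0$ as the distance between $x$ and $y$ tends to infinity. Almost surely, $F$ has infinitely many trees.*

## 4 Application to the integer lattice

The square lattice is recurrent, and we do not know which alternative of Theorem 2 it satisfies. The limit nevertheless exists under both. Under (R), we apply Theorem 1 on a double cover of the punctured plane to produce a circuit around a given vertex.

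**Theorem 4.** *Give the arcs of the nearest-neighbor lattice $\mathbb Z^d$ independent standard exponential weights.*

1. *For every $d\ge2$, there is a forest $F$ such that $F_D\to F$ almost surely.*
2. *For $d\ge3$, almost surely every tree of $F$ has one end.*
3. *For $d\ge5$, almost surely $F$ has infinitely many trees. Moreover, $\sum_{\|z\|_\infty\le R}\mathbb P(0\sim z)\le C_dR^4$ for all integers $R\ge1$.*

*Remark 3.* The exponent $4$ is that of the uniform spanning forest. For the undirected minimal spanning forest, Jackson and Read (2010) predict six-dimensional trees and critical dimension six. Theorem 4 shows that the directed forest is already disconnected in dimension five.

## 5 Discussion

The competing exponentials likelihood exposes a reversal symmetry of the contraction algorithm. This symmetry replaces the monotonicity on which the theory of undirected forests rests.

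Three questions are not settled here. First, we do not know whether $F$ is connected on $\mathbb Z^d$ for $d=2,3,4$; Theorem 1 bounds the Green function only from above. Second, it remains to decide between (T) and (R) on $\mathbb Z^2$. Third, the law of $F_D$ depends on the weight distribution, and our argument uses the exponential law in an essential way. Other distributions would need a substitute for (3).

# Supplementary Materials

## A Proof of the Theorems

### A.1 Proof of Lemma 1

By construction, the exit arc of a block properly contained in a block $S$ ends in $S$.

For (a), if no $S_i$ were ever merged, they would all be parts in a common round and would then be merged. So consider the first round in which one of them, say $S_1$, is merged. In this round each $S_i$ is a union of parts, and $S_1$ points to a part inside $S_2$.

If $S_2$ were not itself a part, every part inside it would point into $S_2$, and the cycle could not return to $S_1$. So $S_2$ is a part. Repeating the argument shows that the merged cycle is $S_1,\dots,S_m$.

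For (b), equation (1) gives, for every arc $e$,

$$
X_e\ge\sum_{B\subset D:\ e\in\partial B}h_B,
$$

with equality if $e$ is the exit arc of a block contained in $D$. An arborescence contains at least one arc of $\partial B$ for every block $B\subset D$. Its weight is therefore at least $\sum_{B\subset D}h_B$.

The proposed arc set is an arborescence, because by (a) the exit arcs of the maximal blocks form no cycle. It consists of exit arcs. By induction in (2), it contains exactly one arc of each $\partial B$. Hence it attains the lower bound.

For (c), we prove the first two assertions by induction on $|S|$, the case of a singleton being clear. The walk enters a child of $S$ and stays there until that child is active. It then follows the exit arc to the next child, which it has not yet visited, and continues around the cycle. The exit arc of the last child closes the cycle and makes $S$ active. Earlier members of the chain play no part in these steps.

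Every state is a chain, by (a). Conversely, applying the first assertion to the successive members of a chain from $x$ shows that the walk reaches this chain. Each step either enlarges the visited set or coarsens its partition, so no state recurs. ∎

### A.2 Proof of Lemma 2

Fix a shape with $x\in S_1$. List its sets so that each comes after its subsets and $S_m$ comes last. Every set $B\ne S_m$ has a prescribed outgoing arc, in its cycle or in the chain.

Call the expression minimized in (1), computed with the sets of the shape, the *residual weight* of $e$. By Lemma 1 and induction along the list, the walk passes through the shape exactly when, at each $B\neq S_m$, the prescribed arc has the least residual weight.

Condition on the prescribed winners and on the heights of the sets listed before $B$. An arc $e\in\partial B$ has taken part only in the races of the proper subsets of $B$ that contain $e^-$. It has lost all of them, since their prescribed arcs end in $B$. By memorylessness, the residual weights on $\partial B$ are independent exponentials with their original rates. Taking the order of the list to be that of the walk, this proves the first assertion.

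It also shows that each $B\ne S_m$ contributes the factor $\lambda_{e_B}\exp\{-\lambda(B)h_B\}\,dh_B$. The last set is still active after time $h$ with probability $\exp\{-\lambda(S_m)h\}$. It is left by $e$ at that time with density $\lambda_e\exp\{-\lambda(S_m)h\}$.

A state precedes $\tau$ exactly when all its sets lie in $D$. Summing over shapes gives (4) and (5). ∎

### A.3 Proof of Theorem 1

The walk makes at most $2|D|$ steps up to time $\tau$, so all moments below are finite.

For (1), taking $\Phi=1$ in (6) gives $\nu_D[T_x]=1$. The exposure $T_y(\omega)=\sum_{B\ni y}h_B$ is invariant under reversal. By (4),

$$
g_D(x,y)=W_D(x\in S_1,\ y\in S_m),
$$

so $g_D$ is symmetric. The product rule and (6) now give

$$
\nu_D[T_xT_y]=\nu_D\Big[\int T_y\,dT_x+\int T_x\,dT_y\Big]=\mathbb E_xT_y+\mathbb E_yT_x=2g_D(x,y).
$$

For (2), part (1) gives $\nu_D[\langle\mu,T\rangle^2]=2\langle\mu,g_D\mu\rangle$, which proves the lower bound.

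For the upper bound, let $f=G_D\mu$, extended by zero outside $D$. Then $\mathcal E(f)=\langle\mu,G_D\mu\rangle$, and $\sum_{e^-=x}\lambda_e\nabla f(e)=-\mu(x)$ for $x\in D$. Opposite arcs cancel, so

$$
\sum_{e\in\partial S}\lambda_e\nabla f(e)=-\sum_{x\in S}\mu(x)\qquad\text{for all }S\subset D.\tag{7}
$$

Let $J$ be the sum of $\nabla f(e)$ over all arcs of the excursion, including the entrance arc $e_0$ and the final arc. By Lemma 2 and (7), the variable

$$
J-\nabla f(e_0)+\langle\mu,T\rangle
$$

is, given $e_0$, the terminal value of a compensated sum of jumps. It has mean zero. Its variance is the expectation of

$$
\int_0^\tau\sum_{e\text{ leaving the active block}}\lambda_e\nabla f(e)^2\,dt\ \le\ \sum_{e^-\in D}\lambda_e\nabla f(e)^2\,T_{e^-}.
$$

Using $\nu_D[T_x]=1$, we obtain

$$
\nu_D\big[(J+\langle\mu,T\rangle)^2\big]\le\sum_{e^-\notin D}\lambda_e\nabla f(e)^2+\sum_{e^-\in D}\lambda_e\nabla f(e)^2=2\mathcal E(f).
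$$

Reversal preserves $\nu_D$ and $T$, and changes the sign of $J$. Hence $\nu_D[J\langle\mu,T\rangle]=0$, and

$$
2\langle\mu,g_D\mu\rangle+\nu_D[J^2]\le2\langle\mu,G_D\mu\rangle.
$$

For (3), stop an excursion at its first visit to $A$. The result is either a single arc from $V\setminus D$ to $A$, or an excursion in $D\setminus A$ from $V\setminus D$ to $A$. Reversing both kinds gives $\nu_D(\text{visit }A)=k_D(A)$. The bound $k_D(A)\le\lambda(A)$ is immediate from the definition.

Finally, for a probability vector $\mu$ on $A$, the Cauchy–Schwarz inequality gives

$$
1=\big(\nu_D[\langle\mu,T\rangle]\big)^2\le\nu_D(\text{visit }A)\cdot2\langle\mu,G_D\mu\rangle.
$$

Optimizing over $\mu$ completes the proof. ∎

### A.4 Proof of Theorem 2

Let $\{x\}=S^1\subset S^2\subset\cdots$ be the blocks containing $x$. The sets containing $x$ in the final history of the walk from $x$ are exactly the $S^i\subset D$. Hence, for this walk,

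$$
T_x=\sum_{i:\,S^i\subset D}h_{S^i}\ \uparrow\ H_x\qquad\text{as }D\uparrow V.\tag{8}
$$

**Finite height implies finitely many blocks.** Fix $j\ge1$ and $\delta>0$. For a history $\omega$, let $U(\omega)$ be the sum of $h_B$ over its sets containing $x$, omitting the $j$ smallest such sets. Then $U(\omega^*)=U(\omega)$.

Once $U(\omega_t)$ is positive, it increases at unit speed whenever $x$ is active. So an excursion spends time at most $\delta$ with $x$ active and $0<U\le\delta$. Apply (6) with $\Phi=\mathbf 1\{0<U\le\delta\}$, and then Theorem 1(3):

$$
\mathbb P\Big(0<\sum_{i>j:\,S^i\subset D}h_{S^i}\le\delta\Big)\le\delta\,\nu_D(\text{visit }x)\le\delta\,\lambda(\{x\}).\tag{9}
$$

Consider the event that $x$ lies in infinitely many blocks and $H_x<\infty$. On it, the event in (9) occurs for every large $j$ and, given $j$, for every large $D$. Two applications of Fatou's lemma bound its probability by $\delta\lambda(\{x\})$. Since $\delta$ is arbitrary, this probability is zero.

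**Infinite height implies that the blocks exhaust $V$.** Suppose that an arc $e$ leaves $\bigcup_iS^i$. By (1), $X_e\ge\sum_{i:\,e^-\in S^i}h_{S^i}$, and this sum omits only finitely many terms of $H_x$. Thus $H_x=\infty$ forces $\bigcup_iS^i=V$.

**The dichotomy.** By Lemma 1(b), the sum in (8) is the weight of $F_D$ minus the weight of $F_{D\setminus\{x\}}$. Changing finitely many arc weights changes this difference by an amount that is bounded uniformly in $D$. So $\{H_x=\infty\}$ is a tail event and has probability zero or one.

If it has probability one for some $x$, then (R) holds. Otherwise (T) holds. The alternatives exclude each other, because blocks are finite and $V$ is infinite.

On a transient network, (8) and Theorem 1(2) give $\mathbb EH_x=\lim_Dg_D(x,x)\le G(x,x)<\infty$. Hence (T) holds.

Finally, under (T), let $S$ be the largest block containing $x$. For every finite $D\supset S$, Lemma 1(b) shows that the arc of $F_D$ at $x$ is that of $F(S,e_S^-)\cup\{e_S\}$. This proves convergence. ∎

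### A.5 Proof of Theorem 3

We use three standard facts about the ordinary walk on a Cayley graph (see Woess, 2000). Let $p_t$ be its transition kernel.

- By theorems of Gromov and Varopoulos, for each integer $k\ge1$, either the group has polynomial growth of degree less than $k$, or $p_t(x,y)\le Ct^{-k/2}$.
- Polynomial growth of degree at most two implies recurrence.
- By Kesten's theorem, $G$ is a bounded operator on $\ell^2(V)$ if the group is nonamenable.

Let $\Delta$ be the degree and $o$ the identity. Let $\Gamma_y$ be the infinite set of vertices visited by the walk from $y$. By Lemma 1, it is the union of the maximal blocks of $V$ reached from $y$ along exit arcs, and it contains the directed path of $F$ from $y$.

For a sequence $\gamma=(v_1,\dots,v_m)$ of distinct vertices, let $E_\gamma$ be the event that these are, in order, the first $m$ vertices visited by the walk from $v_1$. This event depends only on arcs with tails in $\gamma$.

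**One end.** Under (C1), for every finite $A$ and every $x$,

$$
\sum_{y\in A}G(x,y)\le\int_0^\infty\min\{1,C|A|t^{-3/2}\}\,dt\le C'|A|^{2/3}.
$$

Taking $\mu$ uniform on $A$, Theorem 1(3) gives a constant $c>0$ such that

$$
\nu_D(\text{visit }A)\ge c|A|^{1/3}\qquad\text{for all finite }D\supset A.\tag{10}
$$

Fix a finite $D\ni o$. Using auxiliary randomness, we grow a set $A_t$ from $A_0=V\setminus D$. Each arc from $A_t$ to its complement is selected at rate one. When an arc is selected, we run the walk from its head until it enters $A_t$, and instantly add its range to the set.

Weights with tails outside $A_t$ have not been examined. So excursions are added with conditional intensity $\nu_{V\setminus A_t}$. By Theorem 1(3) and (10), for $\gamma\subset D$ of length $m$,

$$
\mathbb P(o\in A_t)\le\Delta t,\qquad\mathbb P(A_t\cap\gamma=\varnothing)\le\exp(-ctm^{1/3}).\tag{11}
$$

The second event is decided without examining arcs with tails in $\gamma$. It is therefore independent of $E_\gamma$.

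By Lemma 1 and induction on the additions, $A_t\cap D$ is a union of maximal blocks of $D$ whose exit arcs end in $A_t$. Thus any walk that enters $A_t$ remains there until it leaves $D$. In particular, if $\gamma\subset D$ ends at $o$, the event $E_\gamma$ occurs, and $o\notin A_t$, then $A_t\cap\gamma=\varnothing$.

Let $v_m(y)$ be the $m$th vertex visited from $y$. Translation invariance gives

$$
\sum_{\gamma:\ |\gamma|=m,\ v_m=o}\mathbb P(E_\gamma)=\sum_y\mathbb P(v_m(y)=o)=\sum_y\mathbb P(v_m(o)=y^{-1})=1.
$$

Combining these facts with (11) and letting $D\uparrow V$, we obtain

$$
\mathbb P\big(v_m(y)=o\text{ for some }y\text{ and some }m\ge n\big)\le\Delta t+\sum_{m\ge n}\exp(-ctm^{1/3}).
$$

Let $n\to\infty$ and then $t\to0$. Since $v_m(y)$ is within distance $m$ of $y$, almost surely only finitely many $y$ satisfy $o\in\Gamma_y$.

Hence each vertex is reached along $F$ from only finitely many vertices. As out-degrees equal one, a simple path that takes one step against the orientation must continue against it. So every infinite simple path follows the orientation. Any two such paths in the same tree merge, which proves (1).

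**Infinitely many trees.** The kernels $g_D$ increase to a symmetric, translation-invariant kernel $g$. By Theorem 1(2), we have $0\preceq g\preceq G$ as quadratic forms on every finite set. We claim that $g(o,\cdot)\in\ell^2(V)$ under (C2).

If the group is nonamenable, then $G$ is a bounded operator. Hence so is $g$, and the claim follows.

In the amenable case, note that $\sum_zG(o,z)^2=\int_0^\infty t\,p_t(o,o)\,dt<\infty$. Matrices with $0\preceq a\preceq b$ satisfy $\operatorname{tr}a^2\le\operatorname{tr}ab\le\operatorname{tr}b^2$. Thus, for finite $\Lambda$,

$$
\frac1{|\Lambda|}\sum_{x,y\in\Lambda}g(x,y)^2\le\sum_zG(o,z)^2.
$$

Letting $\Lambda$ run through a Følner sequence proves the claim.

Now let $\Gamma_y'$ be a copy of $\Gamma_y$ independent of $\Gamma_x$. For disjoint $\gamma$ and $\gamma'$, the events $E_\gamma$ and $E_{\gamma'}$ are independent. Summing over disjoint sequences of length $m$ and letting $m\to\infty$ gives

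$$
\mathbb P(\Gamma_x\cap\Gamma_y=\varnothing)=\mathbb P(\Gamma_x\cap\Gamma'_y=\varnothing).
$$

A first visit to $z$ makes $\{z\}$ active for a time of mean $1/\Delta$. Therefore $\mathbb P(z\in\Gamma_x)\le\Delta g(x,z)$. If $x\sim y$, the directed paths from $x$ and $y$ meet, and so

$$
\mathbb P(x\sim y)\le\mathbb P(\Gamma_x\cap\Gamma_y'\ne\varnothing)\le\Delta^2\sum_zg(x,z)g(y,z).\tag{12}
$$

By square summability, the right side tends to zero with the distance between $x$ and $y$. For every $m$, we can thus choose $m$ vertices that lie in distinct trees with probability arbitrarily close to one. This proves (2). ∎

### A.6 Proof of Theorem 4

For $d\ge3$, everything except the bound in (3) follows from Theorems 2 and 3.

For that bound, regard $g$ and $G$ as functions in $\ell^2(\mathbb Z^d)$. The relation $0\preceq g\preceq G$ gives $0\le\hat g\le\hat G$ almost everywhere for their Fourier transforms. Let $Q=[-R,R]^d\cap\mathbb Z^d$. By Parseval's identity and the standard estimate $(G*G)(z)\le C(1+|z|)^{4-d}$,

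$$
R^d\sum_{z\in Q}(g*g)(z)\le\sum_{x,y\in Q}(g*g)(x-y)\le\sum_{x,y\in Q}(G*G)(x-y)\le C'R^{d+4}.
$$

The bound now follows from (12).

It remains to prove convergence on $\mathbb Z^2$. By Theorem 2, we may assume (R). Fix a vertex $x$, and let $S^1\subset S^2\subset\cdots$ be the blocks containing it. Every walk visits $x$, by (R) and Lemma 1(c).

**Step 1: reduction to first-entrance arcs.** For $y\ne x$, let $\operatorname{out}(y)$ be the arc at $x$ in $F(S,y)$, where $S$ is any block containing $x$ and $y$. By (2), it does not depend on $S$. Let $\operatorname{in}(y)$ be the arc by which the walk from $y$ first enters $x$.

Take the smallest block containing $x$ and $y$, and let $S'$ be its child containing $x$. In the cycle of children, let $a$ be the arc leaving $S'$ and $b$ the arc entering it. By (2) and Lemma 1(c),

$$
\operatorname{out}(y)=\begin{cases}a,&a^-=x,\\ \operatorname{out}(a^-),&a^-\ne x,\end{cases}\qquad
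\operatorname{in}(y)=\begin{cases}b,&b^+=x,\\ \operatorname{in}(b^+),&b^+\ne x.\end{cases}
$$

Both recursions terminate, and reversing all cycles interchanges them.

Consider a hierarchy in which $x$ belongs to exactly $j$ sets. Integrating out the heights in the proof of Lemma 2, it is the hierarchy on $S^j$ with probability $\prod_B|\partial B|^{-1}$, the product running over all its sets but the largest. This is invariant under reversal. Since $S^j\uparrow\mathbb Z^2$, the families $(\operatorname{out}(y))_{y\ne x}$ and $(\overline{\operatorname{in}(y)})_{y\ne x}$ have the same law.

We will show that $\operatorname{in}(\cdot)$ is almost surely constant outside a finite set. The same then holds for $\operatorname{out}(\cdot)$, and this suffices for the following reason. The arcs $e_{S^j}$ are distinct, so their tails tend to infinity. If $S^j$ is the maximal block of $D$ containing $x$ and $j$ is large, the arc of $F_D$ at $x$ is $\operatorname{out}(e_{S^j}^-)$.

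Call the level sets of $\operatorname{in}(\cdot)$ *classes*. The maximal blocks of $\mathbb Z^2\setminus\{x\}$ cover that set. By Lemma 1, all vertices visited by a walk before it reaches $x$ therefore lie in one class. So each nonempty class is connected and contains a neighbor of $x$.

If one class contains a circuit around $x$, then all other classes are finite, by planarity. We prove that such a circuit exists almost surely.

**Step 2: growing one class.** Fix a large $R$ and a vertex $y$ with $\|y-x\|_\infty=R$. Let $K_0$ be the range of the walk from $y$, stopped on reaching $x$ and including $x$.

Given $K_n$, choose an arc of $\partial K_n$ uniformly, using auxiliary randomness. Run the walk from its head until it enters $K_n$, and add its range to obtain $K_{n+1}$. Each such excursion ends almost surely. At each stage, the weights with tails outside $K_n$ are unexamined.

Given $K_0$, the sequence $(K_n)$ has the law of the blocks containing $K_0$ in the network where $K_0$ is contracted to one vertex. There are infinitely many of these blocks. Theorem 2, applied to the contracted network, gives $K_n\uparrow\mathbb Z^2$.

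Put $A_n=K_n\setminus\{x\}$. Call step $n$ *bad* if its excursion begins or ends at $x$. Call it *closing* if $A_{n+1}$ contains a circuit around $x$. We may suppose that $A_0$ contains no such circuit, since otherwise we are done. Let $N$ be the first step that is bad or closing; it is almost surely finite.

For $n\le N$, the set $A_n$ is connected, lies in the class of $y$, and contains no circuit around $x$. If step $N$ is not bad, the class of $y$ contains a circuit around $x$.

The excursions from $K_n$ that begin at $x$ have mass at most four. By reversal in finite domains and monotone convergence, so do those that end at $x$. Hence, given the past,

$$
\mathbb P(\text{step }n\text{ is bad})\le\frac8{|\partial K_n|}.\tag{13}
$$

**Step 3: a double cover.** Condition on the past, with $n\le N$. Take the double cover of $\mathbb Z^2\setminus\{x\}$ in which a closed path lifts to a closed path exactly when its winding number around $x$ is even. Add one vertex $x$, joined to the eight lifts of its neighbors. All other vertices then have degree four.

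In a connected subset of $\mathbb Z^2\setminus\{x\}$ with no circuit around $x$, every closed path has winding number zero. Such a set lifts to two isomorphic copies with no edges between them. Let $A^+$ and $A^-$ be the two copies of $A_n$.

Let $\Lambda$ be a box centered at $x$ that contains $K_n$. Let $\tilde D$ be the preimage of $\Lambda\setminus\{x\}$, with $A^+$ removed.

For $1\le r\le R$, the square $\{z:\|z-x\|_\infty=r\}$ meets $A_0$. It lifts to a single circuit of length $16r$, which meets both $A^+$ and $A^-$. A function equal to one on $A^-$ and zero on $A^+$ has energy at least $1/(16r)$ on this circuit. The circuits are disjoint, so Theorem 1(3) gives

$$
k_{\tilde D}(A^-)\ge\tfrac12\operatorname{Cap}_{\tilde D}(A^-)\ge\tfrac1{32}\log R.
$$

Now consider an excursion from $K_n$ that stays in $\Lambda$ and is neither bad nor closing. The union of its range with $A_n$ is connected and has no circuit around $x$. So it lifts to an excursion in $\tilde D\setminus A^-$ that begins and ends in $A^-$.

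The lift is injective. It preserves the likelihood (3), because each set of the history keeps its number of boundary arcs. The total mass of these excursions is therefore at most

$$
|\partial A^-|-k_{\tilde D}(A^-)\le|\partial K_n|+4-\tfrac1{32}\log R.
$$

Letting $\Lambda\uparrow\mathbb Z^2$, we find that, given the past,

$$
\mathbb P(\text{step }n\text{ is bad or closing})\ge\frac{\frac1{32}\log R-4}{|\partial K_n|}.\tag{14}
$$

Comparing (13) with (14) on the event $\{N\ge n\}$ and summing over $n$,

$$
\mathbb P(\text{step }N\text{ is bad})\le\frac8{\frac1{32}\log R-4}.
$$

The probability that no class contains a circuit around $x$ is thus at most this quantity for every large $R$, and so it is zero. By Step 1, the arc of $F_D$ at $x$ is almost surely eventually constant. Since there are countably many vertices, $F_D$ converges almost surely. ∎
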